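# A subexponential bound for the number of solutions of the S-unit equation over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let S be a set of s points on a curve of fixed genus, in characteristic zero or large characteristic. We show that x + y = 1 has at most exp(O(s^{3/4} log s)) nonconstant separable solutions in S-units. The previous upper bounds were exponential in s. In large characteristic, no such bound holds with an exponent below 1/2. We also show that Vojta's conjecture implies the bound e^{o(s)} over number fields.

## 1. Introduction

### Known results

How many solutions can x + y = 1 have in S-units when |S| = s?

Over number fields, Evertse [E1] proved a bound exponential in s. Beukers and Schlickewei [BS] proved the bound $2^{8r+8}$ for solutions in a group of rank r. Erdős, Stewart and Tijdeman [EST] conjectured that the maximum over ℚ is $\exp(s^{2/3+o(1)})$, and constructed sets with $\exp(s^{1/2-o(1)})$ solutions. Konyagin and Soundararajan [KS] raised the exponent in the lower bound to $2-\sqrt2$.

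Over function fields the best upper bounds are also exponential, although the abc inequality is classical there:

- Evertse [E2] proved $2\cdot7^{2s}$ in characteristic zero.
- Evertse and Zannier [EZ] proved $3^r$ in characteristic zero. Here r ≤ 2s − 2 is the rank, modulo constants, of the group containing (x, y).
- Koymans and Pagano [KP] proved a bound exponential in the rank in characteristic p.

To my knowledge, no subexponential bound was known, even over ℂ(t).

### New results

Let B be a smooth projective connected curve of genus g over an algebraically closed field F, and let K = F(B). Let S ⊂ B have s ≥ 3 points. Put

$$U(S)=\{u\in K:\ du\neq0,\ \text{all zeros and poles of } u \text{ and } 1-u \text{ lie in } S\}.$$

The condition du ≠ 0 excludes constants and, in characteristic p, p-th powers.

**Theorem 1.** *Suppose that F has characteristic 0, or characteristic p > 3(s + 2g). Then*

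$$|U(S)|\le \exp\big(1300\,(g+1)^{1/4}s^{3/4}\log s\big).$$

This is subexponential for every fixed curve, and uniformly so when $g=o(s/\log^4 s)$. The bound extends to equations with arbitrary coefficients.

**Corollary 2.** *In characteristic 0, for all a, b ∈ K\*, the equation ax + by = 1 has at most $\exp(C(g+1)^{1/4}s^{3/4}\log s)$ solutions in S-units with ax ∉ F. The constant C is absolute.*

In the generality of Theorem 1, the exponent 3/4 cannot be replaced by any number below 1/2.

**Proposition 3.** *For every large prime p there is a set $S\subset\mathbb P^1(\overline{\mathbb F}_p)$ with p/5 < s < p/3 and $|U(S)|\ge\exp(\sqrt s/5)$.*

Our last result is conditional. Its hypothesis is stated in §7.

**Theorem 4.** *Let $\mathcal K$ be a number field. Assume Vojta's conjecture with truncated counting function for $\mathcal K$-points of the varieties $(\mathbb P^1)^n$. Then, uniformly over sets S of s primes, x + y = 1 has at most $e^{o(s)}$ solutions in S-units.*

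Proofs of Vojta's conjecture have recently been announced; see the account in [GHX]. I have not checked them, and the first three results do not use them. The argument for Theorem 4 gives no rate, so its geometric analogue would not yield the power saving of Theorem 1.

The exponent 2/3, small characteristic, and a subexponential bound independent of g are not settled here.

### Method and credit

Caporaso [C] proves uniform bounds by combining boundedness and rigidity. She places all objects in one parameter space controlled by numerical invariants. Rigidity makes the objects isolated, so the complexity of that space bounds their number.

For our problem the natural space is that of degree-d maps B → ℙ¹. Its dimension can be of order s, which gives only exponential bounds. We apply the same principle to a much smaller space: the initial conditions of a differential equation of order $O(s^{3/4})$. Section 3 constructs the equation. Section 4 proves rigidity in the space of initial conditions and applies Bézout's theorem.

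Section 3 combines Green–Griffiths jet differentials [GG] with the hidden-derivative interpolation introduced for Reed–Solomon codes by Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ]; see also [HKS]. We extend that interpolation to functions with poles, to arbitrary multiplicities and to arbitrary base curves, with an explicit bound on the order.

Counting solutions through initial conditions appears in [Ko], [J] and [H]. The linearization by logarithmic derivatives is in the spirit of [EZ].

## 2. Preliminaries

In §§2–5 we assume the hypothesis of Theorem 1. Put h = s + 2g − 2.

**Lemma 5** (Mason, Stothers). *Every u ∈ U(S) has degree at most h and is determined by the divisors $u^*0$, $u^*1$, $u^*\infty$. In particular $|U(S)|\le(3h+1)^s$.*

*Proof.* The forms α = du/u and β = du/(u − 1) are sections of $\Omega^1_B(S)$, which has degree h. Since u = β/(β − α), we get deg u ≤ h.

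The divisor of u determines u up to a scalar, and a point where u = 1 fixes the scalar. Each point of S lies in at most one of the three fibres, with multiplicity at most h. ∎

Fix a nonzero rational differential ω whose divisor of zeros R has degree at most 2g. Take ω = dt if g = 0, and a regular differential otherwise. Define ∂u = du/ω.

Let k ≥ 1, with k < p in characteristic p. For $\Phi\in K[x_0,\dots,x_k]$ write

$$\Phi[u]=\Phi\big(u,\ \partial u,\ \partial^2u/2!,\ \dots,\ \partial^ku/k!\big).$$

Give $x_j$ weight j. A polynomial has *weight at most m* if all its monomials do. For $a\in\mathbb Z_{\ge0}^k$ put

$$x^a=x_1^{a_1}\cdots x_k^{a_k},\qquad |a|=\sum a_j,\qquad \operatorname{wt}(a)=\sum ja_j .$$

The multiplicity of a divisor D at P is written $D_P$.

## 3. Boundedness: a differential equation of small order

**Proposition 6.** *Let E be an effective divisor of degree n on B, and let d ≥ 1. Let k ≥ 100 be an integer, less than p in characteristic p, such that*

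$$k>(36n/d)^3\qquad\text{and}\qquad 5gk\le d .$$

*Then there is a nonzero $\Phi\in K[x_0,\dots,x_k]$ of total degree at most $k^4$ such that Φ[u] = 0 for every u ∈ K of degree d with $u^*0+u^*1+u^*\infty\le E$.*

*Proof.* Set

$$\mu=k^3,\qquad m=k^4,\qquad \ell=3\left\lceil \tfrac23\mu(3+\log k)\right\rceil,\qquad M=\frac{\ell}{3}+\mu,\qquad v=\frac{m^k}{(k!)^2}.$$

Note that $\ell\le k^4$.

**Step 1. Counting monomials.** Let Λ(y) be the number of a with wt(a) ≤ y. The simplex

$$\Big\{\xi\in\mathbb R_{\ge0}^k:\ \sum j\xi_j\le y\Big\}$$

has volume $y^k/(k!)^2$, and the j-th coordinate of its centroid is y/((k + 1)j).

The cubes $a+[0,1)^k$ with wt(a) ≤ y cover this simplex, and they lie in the simplex with parameter y + k². Hence

$$\Lambda(m)\ge v,\qquad \Lambda(m+i)\le v\,e^{1/k+i/\mu}\quad(i\ge0). \tag{1}$$

Integrating $\sum\xi_j$ over the larger simplex gives

$$\sum_{\operatorname{wt}(a)\le m}|a|\ \le\ v\,(1+k^{-2})^{k+1}\frac{m}{k+1}(1+\log k)\ \le\ \Lambda(m)\,\mu\,(2+\log k). \tag{2}$$

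Here we used $(1+k^{-2})^{k+1}\le1+2/k$ and 2(1 + log k) ≤ k.

**Step 2. Jet differentials on ℙ¹.** Define $y_0,\dots,y_k$ by

$$\Big(\sum x_jT^j\Big)\Big(\sum y_jT^j\Big)\equiv1\pmod{T^{k+1}}.$$

For a polynomial Φ in the $x_j$, let $\Phi^\vee$ be $y_0^\ell\Phi$, expressed in the $y_j$. Leibniz's rule gives

$$\Phi^\vee[1/u]=u^{-\ell}\,\Phi[u]. \tag{3}$$

Let V be the space of $\Phi\in F[x_0,\dots,x_k]$ of weight at most m for which $\Phi^\vee$ is a polynomial. The change of variables preserves weight, so $\Phi^\vee$ also has weight at most m. It sends homogeneous elements of degree e to homogeneous elements of degree −e. Thus every element of V has total degree at most ℓ.

To estimate dim V, glue the free $F[x_0]$-module on $\{x^a\}_{\operatorname{wt}(a)\le m}$ to the free $F[y_0]$-module on $\{y^a\}_{\operatorname{wt}(a)\le m}$. This gives a vector bundle $\mathcal E$ of rank Λ(m) on ℙ¹, with $V=H^0(\mathcal E(\ell\cdot\infty))$. The transition matrix is triangular:

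$$x^a=\pm\,y_0^{-2|a|}y^a+\big(\text{an }F[y_0^{-1}]\text{-combination of the }y^{a'}\text{ with }|a'|>|a|\big).$$

Hence $\deg\mathcal E=-2\sum|a|$. By Riemann–Roch, (1) and (2),

$$\dim V\ \ge\ \ell\Lambda(m)-2\sum|a|\ \ge\ 2\mu v. \tag{4}$$

**Step 3. The cost of one order of contact.** Let P ∈ B have local ring $\mathcal O$ and uniformizer π. Let $\mathcal L\subset\mathcal O[x_0,\dots,x_k]$ be the module of polynomials of weight at most m. Write $\Psi[w]_\pi$ for evaluation with d/dπ in place of ∂. If $\Psi\in\mathcal L$ and $w\in\mathcal O$, then $\Psi[w]_\pi\in\mathcal O$.

For c ∈ F, define a substitution $\sigma_c$ by

$$x_0\mapsto c+\pi x_0,\qquad x_j\mapsto \pi x_j+x_{j-1}\quad(1\le j\le k).$$

It preserves $\mathcal L$, and $(\sigma_c\Psi)[w]_\pi=\Psi[c+\pi w]_\pi$.

*Claim.* The subspace $\{\Psi\in\mathcal L:\sigma_c\Psi\in\pi^M\mathcal L\}$ has F-codimension at most

$$\kappa:=24\,v\,\mu^2k^{-1/3}.$$

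To prove this, put $z=x_0-c+\sum_{j=1}^k(-\pi)^jx_j$. The sum $\sigma_cz$ telescopes:

$$\sigma_cz=(-1)^k\pi^{k+1}x_k .$$

Rewrite $\Psi\in\mathcal L$ in the variables $z,x_1,\dots,x_k$, and expand its coefficients in powers of π. Each $x_j$ arising from $x_0$ carries a factor $\pi^j$. So only monomials $\pi^iz^bx^a$ with wt(a) ≤ m + i occur.

Suppose the coefficients of all such monomials with i + (k + 1)b < M vanish. Then $\pi^M$ divides $\sigma_c\Psi$. By (1), the number of these linear conditions is at most

$$\sum_{i=0}^{M-1}\Big(\frac{M-i}{k}+1\Big)\Lambda(m+i)\ \le\ v\,e^{1/k+M/\mu}\sum_{j\ge1}\Big(\frac jk+1\Big)e^{-j/\mu}\ \le\ v\,e^{1/k+M/\mu}\Big(\frac{\mu^2}{k}+\mu\Big).$$

Since $M/\mu\le\frac23\log k+3+1/\mu$, this is at most κ. The claim follows.

**Step 4. Interpolation.** Choose a divisor D of degree 2dμ, and put

$$\mathcal V=H^0(B,\mathcal O_B(D-2mR))\otimes_FV\ \subset\ K[x_0,\dots,x_k].$$

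The first factor has dimension at least 2dμ − 5gkμ ≥ dμ. By (4),

$$\dim\mathcal V\ge2d\mu^2v. \tag{5}$$

At a point P and for j ≥ 1, write $\partial^j=\sum_{i=1}^jf_{ji}(d/d\pi)^i$. Then $\operatorname{ord}_Pf_{ji}\ge-2jR_P$. Indeed, if $R_P=0$, all coefficients are regular. If $R_P\ge1$, each application of ∂ lowers their orders by at most $R_P+1\le2R_P$.

Rewriting $\Phi\in\mathcal V$ in terms of d/dπ therefore costs a pole of order at most $2mR_P$, and does not increase weight. After this rewriting, $\pi^{D_P}\Phi$ and $\pi^{D_P}\Phi^\vee$ both lie in $\mathcal L$.

For each P in the support of E, consider the three pairs

$$(\Psi_0,c)=(\pi^{D_P}\Phi,\,0),\qquad(\pi^{D_P}\Phi,\,1),\qquad(\pi^{D_P}\Phi^\vee,\,0).$$

For each pair, require successively that

$$\Psi_1:=\pi^{-M}\sigma_c\Psi_0\in\mathcal L,\qquad \Psi_{i+1}:=\pi^{-M}\sigma_0\Psi_i\in\mathcal L\quad(1\le i<E_P).$$

By Step 3, each requirement imposes at most κ linear conditions on the subspace cut out by the earlier ones. The total number of conditions is at most

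$$3n\kappa=72\,n\,v\,\mu^2k^{-1/3}<2d\mu^2v .$$

By (5), some nonzero $\Phi\in\mathcal V$ satisfies them all.

**Step 5. Vanishing.** Let u be as in the statement. Suppose that P has multiplicity e ≥ 1 in $u^*c$, where c ∈ {0, 1}. Then $e\le E_P$, and $u=c+\pi^ew$ with $w\in\mathcal O$. Thus $\Psi_0[u]_\pi=\pi^{eM}\Psi_e[w]_\pi$, and

$$\operatorname{ord}_P\Phi[u]\ge eM-D_P .$$

If u has a pole of order e at P, the same argument for 1/u, together with (3), gives

$$\operatorname{ord}_P\Phi[u]\ge e(M-\ell)-D_P .$$

At every other point, $\operatorname{ord}_P\Phi[u]\ge-D_P$. These lower bounds sum to

$$d(3M-\ell)-2d\mu=d\mu>0 .$$

The divisor of a nonzero function has degree zero, so Φ[u] = 0. ∎

## 4. Rigidity: counting initial conditions

We use the following form of Bézout's theorem. *The common zero set in $F^n$ of any family of polynomials of degree at most e, where e ≥ 1, has at most $e^n$ isolated points.* This follows from [Fu, Example 12.3.1], applied to n general linear combinations of the polynomials.

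Put N = 3h + 2. In characteristic p our hypothesis gives N < p.

**Proposition 7.** *Let 1 ≤ k < N, and let $\Phi\in K[x_0,\dots,x_k]$ be nonzero of total degree at most Δ. Then*

$$\#\{u\in U(S):\Phi[u]=0\}\ \le\ \Delta\,\big(2N(\Delta+1)\big)^{k+1}.$$

*Proof.* Use the variables $X_j=j!\,x_j$, so that $X_j[u]=\partial^ju$. We argue by induction on Δ. If Φ ∈ K\*, there are no solutions. So assume that Φ has positive degree.

**Step 1. Reduction to nonsingular solutions.** Suppose that all the partial derivatives $\partial\Phi/\partial X_j$ vanish. Then the characteristic is p. Using a basis $1,t,\dots,t^{p-1}$ of K over $K^p$, write $\Phi=\sum t^i\Phi_i^p$. The equation Φ[u] = 0 forces $\Phi_i[u]=0$ for every i. Some $\Phi_i$ is nonzero and has smaller degree, so induction applies.

Otherwise, let r be the largest index with $H:=\partial\Phi/\partial X_r\ne0$. Induction bounds the number of u with H[u] = 0. It remains to show that

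$$U'=\{u\in U(S):\Phi[u]=0,\ H[u]\neq0\}$$

has at most $(2N(\Delta+1))^{k+1}$ elements.

**Step 2. A vector field.** Extend ∂ to $K[X_0,X_1,\dots]$ by $\partial X_j=X_{j+1}$. We have $\Phi\in A[X_0,\dots,X_r]$, where A = K in characteristic 0 and $A=K[X_{r+1}^p,\dots,X_k^p]$ in characteristic p. The ring A is stable under ∂. Hence

$$\partial^{\,k+1-r}\Phi=HX_{k+1}+G,\qquad G\in K[X_0,\dots,X_k],\quad\deg G\le\Delta .$$

Let δ be the derivation of $K(X_0,\dots,X_k)$ that equals ∂ on K and satisfies

$$\delta X_j=X_{j+1}\quad(j<k),\qquad \delta X_k=-G/H .$$

Put $Q=X_0(X_0-1)H$. For u ∈ U′ and $f\in K[X_0,\dots,X_k,1/Q]$, we have

$$(\delta f)[u]=\partial(f[u]). \tag{6}$$

The polynomial Q has degree at most Δ + 1. The operator Qδ preserves polynomials and raises degree by at most Δ + 1. Moreover,

$$\delta(f/Q^e)=\frac{Q\cdot Q\delta f-e\,f\cdot Q\delta Q}{Q^{e+2}}.$$

For c ∈ {0, 1} put $f_c=X_1/(X_0-c)$. By induction on j, $Q^{2j+1}\delta^jf_c$ is a polynomial of degree at most (2j + 1)(Δ + 1). Therefore

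$$Q^{2N}\delta^jf_c\ \text{ is a polynomial of degree at most }2N(\Delta+1)\qquad(0\le j<N). \tag{7}$$

**Step 3. The parameter space.** The set U′ is finite by Lemma 5. So we can choose P ∉ S such that:

- ω has no zero or pole at P;
- the coefficients of H and G are regular at P;
- $(X_1Q)[u]$ is a unit at P for every u ∈ U′.

Let $\mathcal O$ be the local ring at P, with maximal ideal $\mathfrak m$. The ring $\mathcal R=\mathcal O[X_0,\dots,X_k,1/Q]$ is stable under δ. For $w\in F^{k+1}$ with Q(P, w) ≠ 0, define

$$\tau_w:\mathcal R\to F[T]/(T^N),\qquad \tau_w(f)=\sum_{j<N}(\delta^jf)(P,w)\,\frac{T^j}{j!}.$$

This is a ring homomorphism, and

$$\tau_w(\delta f)\equiv \tfrac{d}{dT}\tau_w(f)\pmod{T^{N-1}}. \tag{8}$$

Its restriction τ to $\mathcal O$ is independent of w. It sends a uniformizer to T times a unit, so $\ker\tau=\mathfrak m^N$.

Let $\Omega=\{a\in K:a\omega\in H^0(\Omega_B^1(S))\}$, an F-subspace of $\mathcal O$. Define

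$$W=\{w\in F^{k+1}:\ w_1Q(P,w)\ne0,\ \ \tau_w(f_0)\in\tau(\Omega),\ \ \tau_w(f_1)\in\tau(\Omega)\}.$$

Membership in τ(Ω) is a system of linear conditions on the Taylor coefficients. By (7), W is an open subset of the zero set of a family of polynomials of degree at most 2N(Δ + 1).

Each u ∈ U′ gives a point $w=(\partial^ju(P))_{0\le j\le k}$. By (6), $\tau_w(f)=\tau(f[u])$ for all $f\in\mathcal R$. Since $f_c[u]\,\omega=du/(u-c)$, we have w ∈ W.

Two elements of U′ with the same w have the same image under τ. Their difference vanishes to order at least N at P and has at most 2h < N poles, so it is zero. Thus |U′| ≤ |W|.

**Step 4. The set W is finite.** Let w ∈ W. Choose $a_0,a_1\in\Omega$ with $\tau(a_c)=\tau_w(f_c)$. We have

$$f_1-f_0=\frac{X_1}{X_0(X_0-1)},\qquad \frac{f_1}{f_1-f_0}=X_0 .$$

So $a_1-a_0$ is a unit of $\mathcal O$, and $u:=a_1/(a_1-a_0)$ satisfies $\tau(u)=\tau_w(X_0)$. Since k < N, this gives

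$$w_j=(\partial^ju)(P)\qquad(0\le j\le k). \tag{9}$$

In particular du ≠ 0 and u(P) ∉ {0, 1}. Also deg u ≤ h, because u is a ratio of two sections of $\Omega^1_B(S)$.

For c ∈ {0, 1}, consider the differential

$$\eta_c=\frac{du}{u-c}-a_c\,\omega .$$

By (8), it vanishes at P to order at least N − 1 = 3h + 1. Its poles are simple, and there are at most s + 2h of them. If it were nonzero, it would have at most 2g − 2 + s + 2h = 3h zeros. Hence $\eta_c=0$.

Taking residues shows that the order of u − c at each point outside S is zero in F. This order has absolute value at most h, which is less than p in characteristic p. So the order is zero, and u ∈ U(S).

By (9), u determines w. Hence W is finite by Lemma 5. Its points are therefore isolated in the zero set of Step 3, and Bézout's theorem gives $|W|\le(2N(\Delta+1))^{k+1}$. ∎

## 5. Proof of Theorem 1

Put $L=144(g+1)^{1/4}s^{3/4}$. It suffices to prove $|U(S)|\le s^{9L}$.

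Suppose first that L > s. Since 3h + 1 ≤ 9 max(s, g), Lemma 5 gives

$$\log|U(S)|\le s\log(9s)+s\log\max(1,g/s)\le3s\log s+4g^{1/4}s^{3/4}\le4L\log s .$$

Now suppose that L ≤ s, that is, $s\ge144^4(g+1)$. Then h < 2s and N ≤ 4s. Put

$$k=\big\lfloor (s/(g+1))^{3/4}\big\rfloor+1\le 2\,(s/(g+1))^{3/4}.$$

Then 100 ≤ k ≤ L/72 < N and 5gk ≤ L. We count the solutions of each degree d ≤ h.

**Small degree: d ≤ L.** There are at most $s^{3d}$ triples of effective divisors of degree d supported on S. By Lemma 5, there are at most $s^{3L}$ solutions of degree d.

**Large degree: d > L.** For a solution u, the divisor $D(u)=u^*0+u^*1+u^*\infty$ has degree 3d. Call a point *heavy* if its multiplicity in D(u) exceeds d/L. There are fewer than 3L heavy points, each of multiplicity at most h. Define

$$E(u)=\sum_{P\text{ heavy}}D(u)_P\,P+\lfloor d/L\rfloor\sum_{P\in S}P .$$

Then D(u) ≤ E(u). The number of possible divisors E(u) is at most $(sh+1)^{3L}\le s^{7L}$.

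Fix one such divisor E. Its degree satisfies n ≤ 3d + sd/L ≤ 4sd/L. Hence

$$(36n/d)^3\le(144s/L)^3=(s/(g+1))^{3/4}<k .$$

Also 5gk ≤ L < d. By Proposition 6, all solutions of degree d with E(u) = E satisfy one nonzero differential equation of order at most k and total degree at most $\Delta=k^4\le16s^3$.

Since $2N(\Delta+1)\le s^5$, Proposition 7 bounds the number of these solutions by $s^{5(k+2)}\le s^L$.

Each degree thus contributes at most $s^{8L}$ solutions. Summing over d gives $|U(S)|\le h\,s^{8L}\le s^{9L}$. ∎

## 6. Coefficients and the lower bound

### Proof of Corollary 2

We use two published results in characteristic 0.

- Evertse [E2]: ax + by = 1 has at most $2\cdot7^{2s}$ solutions in S-units with ax ∉ F.
- Brownawell and Masser [BM]: if six S-units sum to zero and no nonempty proper subsum vanishes, then the point of ℙ⁵(K) they define has height at most 10(s + 2g).

By the first result we may assume g ≤ s. We may also assume that there are at least 63 solutions. The following reduction uses the three-solution determinant, as in [EGST].

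Multiplying a and b by S-units, we may assume that (1, 1) is a solution. Let (ξ, η) be another one. Then ξ ≠ 1, η ≠ 1 and ξ ≠ η. The line ax + by = 1 has equation

$$(\eta-\xi)+(x-\eta x)+(\xi y-y)=0. \tag{10}$$

Each of the 62 nonempty proper subsums of these six terms is a nonzero polynomial of degree at most one in x and y.

Suppose one of them vanishes on the whole line. Then it and its complement are both nonzero multiples of the left side of (10). So it contains exactly one term from each bracket. The line then has an equation with S-unit coefficients, and a and b are S-units.

Otherwise each subsum vanishes at no more than one point of the line. Some solution (x, y) then has no vanishing subsum. By [BM], the function

$$ax=\frac{x-\eta x}{\xi-\eta}$$

has degree at most 10(s + 2g) ≤ 30s. Add to S the zeros and poles of ax and of by = 1 − ax. This adds at most 90s points.

In both cases a and b are S′-units for some S′ ⊃ S with |S′| ≤ 91s. The map (x, y) ↦ ax injects the solutions being counted into U(S′), and Theorem 1 applies. ∎

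### Proof of Proposition 3

We adapt the pigeonhole argument of [EST]. Choose $S_0\subset\mathbb F_p$ of size ⌊p/4⌋, and put $d=\lfloor\sqrt p/10\rfloor$.

Consider ordered pairs $(f_1,f_2)$ of coprime monic squarefree polynomials of degree d with all roots in $S_0$. For large p, their number is at least

$$\frac{(|S_0|-2d)^{2d}}{(d!)^2}\ge\Big(\frac{p}{5d}\Big)^{2d}\ge(4p)^d .$$

The difference $f_1-f_2$ is nonzero and has degree less than d, so it takes at most $p^d$ values. Some value f occurs at least $4^d$ times.

Let S consist of $S_0$, the roots of f, and ∞. Then p/5 < s < p/3. The corresponding functions $f_1/f_2$ are distinct and have degree d < p, so they lie in U(S). Finally, $4^d\ge\exp(\sqrt s/5)$ for large p. ∎

## 7. Number fields: proof of Theorem 4

Let ht denote the logarithmic Weil height relative to $\mathcal K$. For $x\in\mathcal K\setminus\{0,1\}$, let supp x be the set of primes at which x or 1 − x is not a unit. For a finite set T of primes, put $r(T)=\sum_{\mathfrak p\in T}\log N\mathfrak p$.

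We assume the following case of [V, Conjecture 2.3]. It concerns $(\mathbb P^1)^n$, the divisor $\bigcup_i\{x_i\in\{0,1,\infty\}\}$, and ε = 1/2.

> **Hypothesis.** For every n there are a nonzero polynomial $G_n$ in n variables and a constant $c_n\ge0$ such that
> $$\tfrac12\sum_{i=1}^n\operatorname{ht}(x_i)\le r\Big(\bigcup_i\operatorname{supp}x_i\Big)+c_n$$
> for all $x_1,\dots,x_n\in\mathcal K\setminus\{0,1\}$ with $G_n(x_1,\dots,x_n)\neq0$.

Let ν(S) be the number of x with supp x ⊂ S. It is finite by [E1]. Fix λ > 0. We show that $\nu(S)\le C(\mathcal K,\lambda)\,e^{\lambda|S|}$, which proves the theorem. We may assume ν(S) > 0.

Choose T ⊂ S maximizing $\nu(T)e^{-\lambda|T|}$. Then $\nu(S)\le\nu(T)e^{\lambda|S|}$, so it suffices to bound ν(T) in terms of $\mathcal K$ and λ.

Put $\rho=1-e^{-\lambda}$. By maximality, $\nu(T\setminus\{\mathfrak p\})\le e^{-\lambda}\nu(T)$ for each $\mathfrak p\in T$. So each prime of T lies in the support of at least a proportion ρ of the solutions for T.

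The mean of r(supp x) over these solutions is therefore at least ρ r(T). Since r(supp x) ≤ r(T) always, at least ρν(T)/2 of the solutions satisfy

$$r(\operatorname{supp}x)\ge\rho\,r(T)/2. \tag{11}$$

We also have $r(\operatorname{supp}x)\le3\operatorname{ht}(x)+c_0$, where $c_0=[\mathcal K:\mathbb Q]\log2$.

Put n = ⌈32/ρ⌉. Let $\mathcal A$ be the set of solutions for T that satisfy (11) and have $\operatorname{ht}(x)>\max(c_0,4c_n)$. By Northcott's theorem, the height condition discards at most $C_1(\mathcal K,\lambda)$ elements.

Every $x\in\mathcal A$ has ht(x) ≥ ρ r(T)/8. So every tuple in $\mathcal A^n$ satisfies

$$\tfrac12\sum_i\operatorname{ht}(x_i)>\frac{n\rho}{32}\,r(T)+c_n\ge r(T)+c_n .$$

By the Hypothesis, $G_n$ vanishes on $\mathcal A^n$. As in the fibre-power argument of [CHM], this forces $|\mathcal A|\le\deg G_n$. Hence

$$\nu(T)\le\frac2\rho\,(\deg G_n+C_1).\qquad∎$$
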